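\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand\Cpx{{\mathbf C}}
\newcommand\Nats{{\mathbf N}}
\newcommand\diag{\operatorname{diag}}

\begin{document}

\title[Reduced Coxeter products]{Reduced Coxeter products and the marginal problem in free probability theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A reduced product of tracial von Neumann algebras over an arbitrary Coxeter system is constructed.
It extends the amalgamated free product, and it allows the joint distributions of overlapping
subfamilies to be prescribed.
As a consequence, any consistent family of pair distributions that are free with amalgamation
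up to order four is realized in a single tracial von Neumann algebra.
For pairs that are free up to orders $2m_{st}-1$, a realization always exists if and only if
$1/m_{rs}+1/m_{st}+1/m_{tr}\le1$ for all triples.
It is also shown that the $B$--valued distributions of unitaries $x$, $y$ and $xy$ can be chosen
independently of one another, provided that they are Haar up to order four.
This order is optimal.
\end{abstract}

\maketitle

\section{Introduction and summary of results}

Recall that if $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$,
then every von Neumann subalgebra $B$ is the range of a trace preserving conditional expectation $E_B$.
The $B$--valued $*$--distribution of $x\in M$ consists of the multilinear functions
\[
(b_1,\ldots,b_n)\mapsto E_B(x_0b_1x_1\cdots b_nx_n),\qquad(x_j\in\{x,x^*\}).
\]
Knowing these functions amounts to knowing the tracial algebra generated by $B$ and $x$.
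Any family of such distributions can be realized in one tracial algebra, by means of
Voiculescu's free product with amalgamation over $B$ (see~\cite{V85} and~\cite{P}).
The variables are then free, and the distributions of their sums and products are determined.
The theory of these free convolutions is due to Voiculescu~\cite{V87}, \cite{V95} and
Speicher~\cite{Sp}.
Dykema~\cite{D} expressed it through the unsymmetrized R-- and T--transforms, using canonical
random variables on a Fock space over $B$.

In all of this, distributions are prescribed one variable at a time.
This paper is about prescribing distributions that overlap.
There are two basic questions.
The {\em product problem} asks which distributions $xy$ can have when those of $x$ and $y$ are given
but freeness is not assumed.
For unitary matrices and $B=\Cpx$, this is the multiplicative Horn problem, which was solved
in~\cite{AW} and~\cite{Be}.
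The {\em marginal problem} is more general.
We are given tracial algebras $A_s\supseteq B$ for $s\in S$ and, for every pair of distinct indices,
a tracial algebra $A_{st}$ generated by $A_s$ and $A_t$, which we regard as their joint distribution.
Is there one tracial algebra that contains all the $A_{st}$ compatibly?

If pairs are prescribed only along the edges of a tree, then iterated amalgamated free products
give a solution.
The first case of a different nature is a triangle.
For groups, Gersten and Stallings~\cite{St} proved that a triangle of groups with angle sum at most
$\pi$ embeds in its colimit, and Corson~\cite{Co} treated larger index sets; see also~\cite{BH}.
The resulting groups can be infinite and have property~(T) (see~\cite{EJ}), so they need not come
from trees.
For operator algebras, triangles were considered by Bildea~\cite{Bi}.
Reduced constructions are available when the pairs have a special form, notably for graph
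products~\cite{Ml}, \cite{CF} and for Hecke von Neumann algebras~\cite{Dy}.
Etingof and Rains~\cite{ER} found the angle condition in the flatness problem for certain
deformations of Coxeter group algebras.
Decompositions of operator algebras indexed by a Coxeter group are also the subject of a recent
preprint of Lescure~\cite{L}.
For a general pair distribution there is no group basis and there is no braid relation, and the
main difficulty is to produce a positive trace.

We say that $A_s$ and $A_t$ are {\em free to order $n$} over $B$ if
\begin{equation}\label{eq:order}
E_B(a_1a_2\cdots a_k)=0\qquad(1\le k\le n)
\end{equation}
whenever the $a_j$ are taken alternately from $A_s\cap\ker E_B$ and $A_t\cap\ker E_B$.
Nothing is assumed about longer words.
Fix numbers $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$.
We will prove (Theorem~\ref{thm:marginal}) that
{\em the marginal problem has a solution for every family of pairs that are free to orders
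$2m_{st}-1$ if and only if}
\begin{equation}\label{eq:curv}
\frac1{m_{rs}}+\frac1{m_{st}}+\frac1{m_{tr}}\le1\qquad\text{\em for all distinct }r,s,t\in S.
\end{equation}
The algebras and the set $S$ are arbitrary.
In particular, freeness to order four always suffices, and freeness to order three does not.
Applied to group von Neumann algebras, this gives back the embedding theorem of Gersten and Stallings.

The solution is canonical, and it is the two--dimensional case of a general construction.
Let $(W,S)$ be any Coxeter system, and let compatible tracial algebras $A_I$ be given for the
subsets $I\subseteq S$ that generate finite subgroups $W_I$.
We define a notion of independence, called {\em $W$--freeness}, for such a family.
It determines the joint distribution, and it is Voiculescu's freeness when all $m_{st}=\infty$.
Our main result, Theorem~\ref{thm:main}, is a local--to--global principle:
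{\em a $W$--free realization exists if and only if each $A_I$ is $W_I$--free}.
We call this realization the {\em reduced Coxeter product}.
For $|I|=2$, the local condition is exactly~\eqref{eq:order} with $n=2m_{st}-1$.

For the product problem we obtain the following (Theorem~\ref{thm:product}).
{\em Take any three tracial $B$--valued $*$--distributions of unitaries whose moments of order at most
four are those of a Haar unitary free from $B$.
Then they are the distributions of $x$, $y$ and $xy$ for some unitaries $x$ and $y$ in a tracial
algebra.}
Again, order three is not enough.
Another consequence is that every symmetric pair distribution that is free to order four
belongs to an infinite exchangeable sequence.

The construction takes place on a Fock space $\bigoplus_{w\in W}H_w$, which is built by induction on
the length of $w$.
This plan is borrowed from the constructions of buildings by Ronan~\cite{R} and by Ronan and
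Tits~\cite{RT}.
We claim no priority for the idea of a grading by $W$, or for the case in which the local algebras
are spanned by reduced products, as they are for graph products and Hecke algebras.
In general, a part of $H_w$ is not reached by creation operators, and such parts have to be completed
freely at later stages.
The key step, Proposition~\ref{prop:fold}, says that this free structure survives when the grading
is folded by the Demazure product.
It supplies right multiplication operators, and hence the trace.

The paper is arranged as follows.
In~\S\ref{sec:sys}, we fix notation for induced modules and Coxeter systems.
In~\S\ref{sec:Fock}, we define Fock modules and show that they are determined by their seeds.
In~\S\ref{sec:fold}, we study folding.
In~\S\ref{sec:product}, we construct the reduced Coxeter product.
In~\S\ref{sec:marginal}, we treat the marginal problem, and in~\S\ref{sec:unitaries} the product problem.

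\section{Coxeter systems of von Neumann algebras}
\label{sec:sys}

A {\em tracial algebra} is a von Neumann algebra with a specified faithful normal tracial state,
always written $\tau$.
Embeddings are unital, normal and trace preserving.
A {\em $P$--module} is a Hilbert space with a normal unital $*$--representation of $P$.
We write $[X]$ for the closed linear span of $X$.

Let $P\subseteq Q$ be tracial algebras and let $V$ be a $P$--module.
The induced $Q$--module $Q\otimes_PV$ is obtained from the algebraic tensor product by separation and
completion with respect to
\[
\langle a\otimes\xi,b\otimes\eta\rangle=\langle E_P(b^*a)\xi,\eta\rangle.
\]
Induction commutes with direct sums, and there are canonical identifications
\begin{equation}\label{eq:stages}
Q\otimes_P(P\otimes_NV)=Q\otimes_NV,\qquad Q\otimes_PL^2(P)=L^2(Q).
\end{equation}

\begin{defi}
Let $H$ be a $Q$--module.
For each $i$, let $P_i\subseteq Q$ be a von Neumann subalgebra and let $V_i\subseteq H$ be a
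$P_i$--submodule.
We say $H$ is {\em freely generated} by the $P_i$--modules $V_i$ if the maps
$a\otimes\xi\mapsto a\xi$ define a unitary
\[
\bigoplus_iQ\otimes_{P_i}V_i\longrightarrow H.
\]
\end{defi}

Let $(W,S)$ be a Coxeter system with matrix $(m_{st})$, identity element $e$ and length function $\ell$.
The set $S$ may be infinite.
For $I\subseteq S$, let $W_I$ be the subgroup generated by $I$.
The set $I$ is {\em spherical} if $W_I$ is finite.
Let
\[
D(w)=\{s\in S\mid\ell(sw)<\ell(w)\}.
\]
A {\em cell of type $I$} is a coset $W_Iw$ with $I$ spherical.
We use the following standard facts.
For the first two, see~\cite[Ch.~2]{BB}; for the third, see~\cite{T}.

\begin{itemize}
\item[(C1)]
Every coset of $W_I$ can be written $W_Iv$, where $\ell(uv)=\ell(u)+\ell(v)$ for all $u\in W_I$.
For such $u$ we have $D(u)\subseteq I$ and $D(uv)\cap I=D(u)$.
Moreover, $W_I\cap W_J=W_{I\cap J}$.
\item[(C2)]
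The set $D(w)$ is always spherical.
A cell of type $I$ has a unique longest element $y$, called its {\em top}.
It is the only element of the cell with $I\subseteq D(y)$.
The top of $W_I$ is written $w_I$.
\item[(C3)]
There is an associative product $*$ on $W$, the {\em Demazure product}, such that for $s\in S$
the element $s*w$ is the longer of $w$ and $sw$.
The monoid $(W,*)$ has identity $e$.
It is presented by the generators $S$, the relations $s*s=s$ and the braid relations.
\end{itemize}

Thus $s\in D(w)$ if and only if $s*w=w$.
We write $w\le_Iz$ if $z=u*w$ for some $u\in W_I$; this relation is transitive.
If $w$ lies in a cell of type $I$, then $w_I*w$ is the top of that cell, by~(C2).

\begin{defi}
A {\em system} over $(W,S)$ is a family of tracial algebras $A_I$, indexed by the spherical sets,
with embeddings $A_J\to A_I$ for $J\subseteq I$ that are compatible with composition.
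We treat these embeddings as inclusions, and we write
\[
B=A_\emptyset,\qquad A_s=A_{\{s\}},\qquad A_s^\circ=A_s\cap\ker E_B.
\]
A {\em realization} of the system is a tracial algebra $M$ with compatible embeddings of all the $A_I$,
whose images generate $M$.
For $T\subseteq S$, we let $M_T$ be the von Neumann subalgebra generated by the $A_I$ with $I\subseteq T$.
\end{defi}

A system over $(W,S)$ restricts to a system over $(W_T,T)$ for every $T\subseteq S$.
A system is fixed throughout the next three sections.

\section{Fock modules}
\label{sec:Fock}

Call $Y\subseteq W$ a {\em lower set} if $sw\in Y$ whenever $w\in Y$ and $s\in D(w)$.
A lower set that contains the top of a cell contains the whole cell.

\begin{defi}
A {\em graded module} on a lower set $Y$ is a family of Hilbert spaces $(H_w)_{w\in Y}$, together
with an $A_I$--module structure on
\[
H_O:=\bigoplus_{w\in O}H_w
\]
for every cell $O\subseteq Y$, where $I$ is the type of $O$.
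We require that if $O'\subseteq O$ is a cell of type $J$, then the inclusion of $H_{O'}$ in $H_O$ is
$A_J$--linear.
An {\em isomorphism} is a family of unitaries $H_w\to H'_w$ whose direct sum over each cell is a module map.
\end{defi}

The notation $H_O$ will be used also for subsets $O$ that are not cells.
When $Y=W$, the cells of type $I$ partition $W$, so all the algebras $A_I$ act compatibly on
$H=\bigoplus_{w\in W}H_w$.

\begin{defi}\label{def:Fock}
Let $H$ be a graded module on $Y$, let $w\in Y$ and let $I$ be spherical.
Put $J=I\cap D(w)$ and, using the action of $A_J$ on $H_{W_Jw}$, let
\[
K_I(w)=\{\xi\in H_w\mid A_J\xi\subseteq H_w\}.
\]
This is an $A_J$--module, and $K_I(w)=K_J(w)$.
We say $H$ is a {\em Fock module} if, for every cell $O\subseteq Y$, of type $I$ say, the
$A_I$--module $H_O$ is freely generated by the $A_{I\cap D(w)}$--modules $K_I(w)$, $w\in O$.

The {\em seed} of $H$ at $w$ is the $A_{D(w)}$--module $K(w):=K_{D(w)}(w)$.
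In particular, $K(e)=H_e$.
A {\em vacuum module} is a Fock module with $H_e=L^2(B)$ and $K(w)=0$ for all $w\ne e$.
\end{defi}

\begin{remark}\label{rem:basic}
(i) The spaces $K_I(w)$ of a direct sum of graded modules are the direct sums of those of the summands.
Hence direct sums and direct summands of Fock modules are Fock modules.
So are their restrictions to smaller lower sets.

(ii) If $s\notin D(w)$, then $K_{\{s\}}(w)$ is the $B$--module $H_w$.
In a Fock module on $W$ we therefore have $\langle a\xi,\eta\rangle=\langle E_B(a)\xi,\eta\rangle$
for $a\in A_s$ and $\xi,\eta\in H_w$.
This means that
\begin{equation}\label{eq:create}
A_s^\circ H_w\subseteq H_{sw}\qquad(s\notin D(w)).
\end{equation}
Thus centered elements act as creation operators.
Their ranges need not span $H_{sw}$; by the next lemma, the missing part is $K_{\{s\}}(sw)$.
\end{remark}

\begin{lemma}\label{lem:tri}
Let $H$ be a graded module on $Y$.
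\begin{itemize}
\item[(i)] If $z\in Y$ and $J\subseteq D(z)$, then
\[
H_{W_Jz}=K_J(z)\oplus\big[A_JH_x\;\big|\;x\in W_Jz,\ x\ne z\big].
\]
\item[(ii)] If $H$ is a Fock module on $W$, then for all $w\in W$ and all spherical $I$,
\[
A_IK_I(w)\subseteq\bigoplus_{z\,:\,w\le_Iz}H_z.
\]
\end{itemize}
\end{lemma}
\begin{proof}
A vector $\xi\in H_{W_Jz}$ is orthogonal to $A_JH_x$ for all $x\ne z$ in the cell if and only if
$A_J\xi\subseteq H_z$.
This proves~(i).

Apply~(i) with $J=I\cap D(z)$.
Every $x\ne z$ in $W_Jz$ is shorter than $z$ and satisfies $x\le_Iz$.
By induction on $\ell(z)$ we get
\[
H_z\subseteq\big[A_IK_I(x)\;\big|\;x\le_Iz\big].
\]
In a Fock module, the spaces $[A_IK_I(x)]$ for $x\in W$ are mutually orthogonal.
Hence $A_IK_I(w)$ is orthogonal to $H_z$ unless $w\le_Iz$.
\end{proof}

\begin{prop}\label{prop:unique}
Let $H$ and $H'$ be Fock modules on a lower set $Y$.
For every $w\in Y$, let $V_w:K(w)\to K'(w)$ be an $A_{D(w)}$--linear unitary between their seeds.
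Then the $V_w$ extend to a unique isomorphism from $H$ onto $H'$.
\end{prop}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem:tri}(i) with $J=D(z)$, by induction on $\ell(z)$.

We construct unitaries $U_y:H_y\to H'_y$ by induction on $\ell(y)$, in such a way that they give a
module map on every cell whose top is $y$.
Suppose this has been done for all elements shorter than $y$.
Let $I=D(y)$ and $O=W_Iy$.
For $z\in O\setminus\{y\}$, the module $K_I(z)$ is defined in terms of a cell with top $z$.
Therefore $U_z$ restricts to an $A_{I\cap D(z)}$--linear unitary from $K_I(z)$ onto $K'_I(z)$.
For $z=y$ we have $V_y$.
Since $H_O$ and $H'_O$ are freely generated by these modules, there is an $A_I$--linear unitary
$T:H_O\to H'_O$ that extends all of these maps.

We claim that $T=U_z$ on $H_z$ for every $z\in O\setminus\{y\}$, and we argue by induction on $\ell(z)$.
Let $J=I\cap D(z)$.
Both $T$ and $\bigoplus_xU_x$ are $A_J$--linear on $H_{W_Jz}$.
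They agree on $K_J(z)$ by construction, and on the $H_x$ with $x\ne z$ by the induction hypothesis.
By Lemma~\ref{lem:tri}(i), they agree on $H_{W_Jz}$.
This proves the claim.

Taking orthogonal complements, we see that $T$ maps $H_y$ onto $H'_y$.
Let $U_y$ be this restriction.
It has the required property, because every cell with top $y$ is contained in $O$.
\end{proof}

\section{Folding}
\label{sec:fold}

In this section, we change the grading of a Fock module while keeping the Hilbert space and the
actions of the algebras.
Let $(W',S)$ be a Coxeter system with the same generating set and the same spherical subsets as $(W,S)$.
Our system is then also a system over $(W',S)$.
The most important case is $W'=W$.

\begin{defi}
A map $p:W'\to W$ is a {\em folding} if
\[
p(s*w)=s*p(w)\qquad(s\in S,\ w\in W').
\]
If $H$ is a graded module on $W'$, then for $y\in W$ we let
\[
H^p_y=\bigoplus_{p(w)=y}H_w.
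\]
\end{defi}

For example, $w\mapsto w*x$ is a folding from $W$ to itself for every $x\in W$.

\begin{prop}\label{prop:fold}
Let $p:W'\to W$ be a folding and let $H$ be a Fock module on $W'$.
Then $H^p$, with the same actions of the algebras $A_I$, is a Fock module on $W$.
Its seed at $y$ is freely generated, as an $A_{D(y)}$--module, by the $A_{D(w)}$--modules $K(w)$
with $p(w)=y$.
\end{prop}
\begin{proof}
Since $s*w=s*(sw)$, we have $s*p(w)=s*p(sw)$, so $p(sw)$ is either $p(w)$ or $sp(w)$.
Hence the preimage of a cell of type $I$ is a union of cells of type $I$, and $H^p$ is a graded module.
Also, $s*w=w$ implies $s*p(w)=p(w)$, so
\begin{equation}\label{eq:descents}
D(w)\subseteq D(p(w)).
\end{equation}

Fix $y\in W$ and a spherical set $I$.
Let $J=I\cap D(y)$ and $F=p^{-1}(y)$.
The space $K^p_I(y)$ associated to $H^p$ is the largest $A_J$--submodule of $H$ that is contained in $H_F$.
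Since $H$ is a Fock module, we have
\[
H=\bigoplus_{w\in W'}[A_JK_J(w)].
\]
If $w\in F$ and $w\le_Jz$, then $z\in F$, because $s*y=y$ for all $s\in J$.
By Lemma~\ref{lem:tri}(ii), the summands with $w\in F$ are therefore contained in $H_F$.
On the other hand, if $w\notin F$, then an $A_J$--submodule contained in $H_F$ is orthogonal to $K_J(w)$,
and hence to $A_JK_J(w)$.
It follows that
\[
K^p_I(y)=\bigoplus_{w\in F}[A_JK_J(w)].
\]
For $w\in F$, the inclusion~\eqref{eq:descents} gives $J\cap D(w)=I\cap D(w)$, so $K_J(w)=K_I(w)$.
We have shown that the $A_J$--module $K^p_I(y)$ is freely generated by the
$A_{I\cap D(w)}$--modules $K_I(w)$, $w\in F$.
With $I=D(y)$, this is the assertion about seeds.

Now let $O\subseteq W$ be a cell of type $I$.
By~\eqref{eq:stages} and what was just shown,
\[
\bigoplus_{y\in O}A_I\otimes_{A_{I\cap D(y)}}K^p_I(y)
=\bigoplus_{w\in p^{-1}(O)}A_I\otimes_{A_{I\cap D(w)}}K_I(w),
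\]
and this identification respects the multiplication maps into $H$.
The right--hand side is mapped unitarily onto $H_{p^{-1}(O)}=H^p_O$, because $p^{-1}(O)$ is a union of
cells of type $I$.
Thus $H^p$ is a Fock module.
\end{proof}

\begin{cor}\label{cor:move}
Let $H$ be a vacuum module on $W$, let $\Omega\in H_e$ be the vector $1\in L^2(B)$, and let $x\in W$.
Then the total space $H$ has a second grading that makes it a Fock module whose only nonzero seed is
$[A_{D(x)}\Omega]$, at $x$.
Moreover, $a\mapsto a\Omega$ extends to a unitary from $L^2(A_{D(x)})$ onto this seed.
\end{cor}
\begin{proof}
Apply Proposition~\ref{prop:fold} to $p(w)=w*x$, and use~\eqref{eq:stages}.
\end{proof}

\begin{cor}\label{cor:seeds}
Suppose there is a vacuum module on $W$.
For every $x\in W$, let $V_x$ be an $A_{D(x)}$--module.
Then there is a Fock module on $W$ whose seed at each $x$ is isomorphic to $V_x$.
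\end{cor}
\begin{proof}
By taking direct sums, we may assume that only one $V_x$ is nonzero.
Like every normal representation, $V_x$ is a submodule of a multiple $V$ of $L^2(A_{D(x)})$.
By Corollary~\ref{cor:move}, there is a Fock module whose only nonzero seed is $V$, at $x$.
Let $q$ be the projection of $V$ onto $V_x$.
By Proposition~\ref{prop:unique}, $2q-1$ extends to an automorphism $U$ of this Fock module, and $U^2=1$
by uniqueness.
The fixed vectors of $U$ form a direct summand, whose only nonzero seed is $V_x$.
\end{proof}

\section{The reduced Coxeter product}
\label{sec:product}

\begin{defi}\label{def:Wfree}
A realization $M$ is {\em $W$--free} if there is an orthogonal decomposition
\[
L^2(M)=\bigoplus_{w\in W}H_w,\qquad H_e=L^2(B),
\]
that makes $L^2(M)$ a vacuum module under left multiplication.
The system is {\em free at} a spherical set $I$ if $A_I$ is a $W_I$--free realization of the system
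restricted to $(W_I,I)$.
It is {\em locally free} if it is free at every spherical set.
\end{defi}

Every system is free at $\emptyset$, and also at each $\{s\}$, where one takes
$H_s=L^2(A_s)\ominus L^2(B)$.
We first record what $W$--freeness says about moments.

\begin{prop}\label{prop:props}
Let $M$ be a $W$--free realization.
\begin{itemize}
\item[(i)] If $s_1s_2\cdots s_k$ is a nonempty reduced word in $W$ and $a_j\in A_{s_j}^\circ$, then
$a_1\cdots a_k\in H_{s_1\cdots s_k}$.
In particular, $E_B(a_1\cdots a_k)=0$.
\item[(ii)] For $T\subseteq S$ we have $L^2(M_T)=H_{W_T}$, and $M_T$ is $W_T$--free.
\item[(iii)] For $T,T'\subseteq S$ we have $E_{M_T}E_{M_{T'}}=E_{M_{T\cap T'}}$.
\end{itemize}
\end{prop}
\begin{proof}
Part~(i) follows from~\eqref{eq:create}.

The space $H_{W_T}$ contains $1$ and is invariant under $A_I$ for every spherical $I\subseteq T$,
so it contains $L^2(M_T)$.
If $z\in W_T\setminus\{e\}$, then $D(z)\subseteq T$ and $K(z)=0$.
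Lemma~\ref{lem:tri}(i) and induction on $\ell(z)$ now give $H_z\subseteq L^2(M_T)$.
The restriction of $H$ to the lower set $W_T$ is a vacuum module for $(W_T,T)$.
This proves~(ii), and~(iii) follows from~(ii) and~(C1).
\end{proof}

\begin{lemma}\label{lem:exist}
A locally free system has a vacuum module on $W$.
\end{lemma}
\begin{proof}
Let $Y_n=\{w\in W\mid\ell(w)\le n\}$.
We construct vacuum modules on these lower sets, each extending the previous one, starting
with $H_e=L^2(B)$.
Suppose $H$ has been constructed on $Y_n$.

Let $y$ have length $n+1$ and let $I=D(y)$.
Write the cell $O=W_Iy$ as $W_Iv$, as in~(C1).
Then $O\setminus\{y\}\subseteq Y_n$.
Because $D(uv)\cap I=D(u)$, the spaces
\[
G_u=H_{uv}\qquad(u\in W_I\setminus\{w_I\})
\]
form a Fock module for $(W_I,I)$ on the lower set $W_I\setminus\{w_I\}$.
(Its seeds are the modules $K_I(uv)$, which need not vanish.)
The system is free at $I$, so Corollary~\ref{cor:seeds} applies to $(W_I,I)$.
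It gives a Fock module $L$ on $W_I$ that has the same seeds as $G$ at all $u\ne w_I$, and seed zero at $w_I$.
By Proposition~\ref{prop:unique}, we may identify $G$ with the restriction of $L$.
Set $H_y=L_{w_I}$, and give every cell with top $y$ the module structure that comes from $L$.

We do this for every $y$ of length $n+1$.
A cell that is contained in $Y_{n+1}$ but not in $Y_n$ has exactly one element $y$ of length $n+1$,
namely its top, and it is contained in $W_{D(y)}y$.
So each new cell receives exactly one module structure.
Compatibility with its subcells and the condition of Definition~\ref{def:Fock} involve only cells
inside $W_{D(y)}y$, and they hold because they hold in $L$.
Finally, $K(y)$ is the seed of $L$ at $w_I$, which is zero.
\end{proof}

\begin{thm}\label{thm:main}
A system of tracial algebras over a Coxeter system $(W,S)$ has a $W$--free realization if and only if
it is locally free.
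Any two $W$--free realizations are isomorphic by a trace preserving isomorphism that is the identity
on every $A_I$.
\end{thm}
\begin{proof}
Necessity is Proposition~\ref{prop:props}(ii) with $T$ spherical.
If $M$ and $M'$ are $W$--free realizations, then by Proposition~\ref{prop:unique} the identity map
of $L^2(B)$ extends to a unitary $L^2(M)\to L^2(M')$ that intertwines all the $A_I$.
This unitary sends $1$ to $1$, so it implements the required isomorphism.

Now suppose the system is locally free, and let $H$ be a vacuum module on $W$.
Let $M$ be the von Neumann algebra on $H$ generated by the actions of all the $A_I$, and let
\[
\phi(x)=\langle x\Omega,\Omega\rangle\qquad(x\in M).
\]
The vector $\Omega$ is cyclic for $M$, by Lemma~\ref{lem:tri}(i) and induction on length.

Fix a spherical set $I$ and apply Corollary~\ref{cor:move} with $x=w_I$, so that $D(x)=I$.
It shows, first, that $\phi$ restricts to the trace of $A_I$.
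Thus the normal representation of $A_I$ on $H$ is faithful.
It also gives a Fock module structure on $H$ whose only nonzero seed is $[A_I\Omega]\cong L^2(A_I)$.
If $u\in A_I$ is unitary, then $a\Omega\mapsto au\Omega$ is an $A_I$--linear unitary of this seed.
By Proposition~\ref{prop:unique}, it extends to a unitary $R_u$ on $H$ that commutes with $A_J$
for {\em every} spherical $J$.
Hence $R_u\in M'$ and $R_u\Omega=u\Omega$.
For all $x\in M$ we get
\[
\phi(u^*xu)=\langle xR_u\Omega,R_u\Omega\rangle=\phi(x).
\]

The centralizer of $\phi$ is thus a von Neumann subalgebra of $M$ that contains every $A_I$.
So $\phi$ is a trace.
It is faithful, since a cyclic trace vector is separating.
Therefore $M$ is a realization, $H=L^2(M)$, and $M$ is $W$--free.
\end{proof}

We call this realization the {\em reduced Coxeter product} of the system.
The next result shows that it inherits the symmetries of the data, and that it does not change
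when the Coxeter matrix is lowered without creating new spherical sets.

\begin{cor}\label{cor:canon}
Let $M$ be a $W$--free realization.
\begin{itemize}
\item[(i)] Let $\pi$ be a permutation of $S$ preserving the Coxeter matrix.
Every family of isomorphisms $A_I\to A_{\pi(I)}$ of tracial algebras that is compatible with the
inclusions extends to a trace preserving automorphism of $M$.
\item[(ii)] Let $(W_0,S)$ have the same spherical subsets as $(W,S)$, and suppose its matrix satisfies
$m^0_{st}\le m_{st}$ for all $s,t$.
Then $M$ is also $W_0$--free.
\end{itemize}
\end{cor}
\begin{proof}
The maps $A_I\to A_{\pi(I)}\subseteq M$ form a $W$--free realization, with grading
$w\mapsto H_{\pi(w)}$.
So~(i) follows from uniqueness.

In $(W_0,*)$, all alternating products of $s$ and $t$ having at least $m^0_{st}$ factors are equal.
By~(C3), the identity on $S$ extends to a monoid homomorphism $p:W\to W_0$.
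This is a folding, and $p^{-1}(e)=\{e\}$ by~\eqref{eq:descents}.
By Proposition~\ref{prop:fold}, $H^p$ is a vacuum module on $W_0$.
\end{proof}

\section{The marginal problem}
\label{sec:marginal}

In this section, we express freeness at a set of two elements in terms of moments, and we
prove that~\eqref{eq:curv} is the exact condition for solving the marginal problem.

By an {\em alternating product} of length $k\ge1$ we mean a product of $k$ elements taken alternately
from $A_s^\circ$ and $A_t^\circ$, beginning with either one.
Its {\em type} is the corresponding word in $s$ and $t$.
The elements of $B$ are counted as alternating products of length zero.

\begin{remark}\label{rem:even}
For $A_s$ and $A_t$ to be free to order $2m-1$, it suffices that $\tau$ vanish on the alternating
products of lengths $2,4,\ldots,2m-2$ that begin in $A_s^\circ$.
Indeed, $A_s^\circ$ and $A_t^\circ$ are $B$--bimodules, so $E_B$ may be replaced by $\tau$
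in~\eqref{eq:order}.
A product of even length can be rotated under the trace.
For odd $k\ge3$, splitting $a_ka_1$ into its expectation and its centered part expresses
$\tau(a_1\cdots a_k)$ in terms of alternating products of lengths $k-2$ and $k-1$.
In particular, freeness to order four is the same as freeness to order five.
\end{remark}

\begin{prop}\label{prop:ranktwo}
Let $I=\{s,t\}$ with $m=m_{st}<\infty$.
A system is free at $I$ if and only if $A_s$ and $A_t$ are free over $B$ to order $2m-1$ in $A_I$.
\end{prop}
\begin{proof}
Suppose the system is free at $I$.
An alternating product of length $k$, with $1\le k\le2m-1$, can be written $b^*a$, where $a$ and $b$ are
alternating products of lengths $\lceil k/2\rceil\le m$ and $\lfloor k/2\rfloor<m$.
Their types are reduced words for different elements of the dihedral group $W_I$.
By Proposition~\ref{prop:props}(i), $\tau(b^*a)=0$.

Conversely, suppose $A_s$ and $A_t$ are free to order $2m-1$.
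We claim that alternating products $a$ and $b$ of different types are orthogonal in $L^2(A_I)$
whenever their lengths add up to at most $2m-1$.
If one has length zero, or if their types begin with different letters, then $b^*a$ is itself an
alternating product.
Otherwise we split the middle factor $b_1^*a_1$ of $b^*a$.
Its centered part gives an alternating product of positive length, and its expectation leads to a
shorter pair of different types.
The claim follows by induction.

Every $u\in W_I\setminus\{w_I\}$ has a unique reduced word, whose length is less than $m$.
Let $H_u\subseteq L^2(A_I)$ be the closed span of the alternating products of this type.
These are mutually orthogonal $B$--modules.
Let $H_{w_I}$ be the orthogonal complement of their sum.
By the claim, it contains the alternating products of length $m$.
Thus, for $r\in I\setminus D(u)$,
\begin{equation}\label{eq:two}
A_r^\circ H_u\subseteq H_{ru},\qquad\text{and}\qquad[A_r^\circ H_u]=H_{ru}\quad\text{if }ru\ne w_I.
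\end{equation}
It follows that $H_u\oplus H_{ru}=[A_rH_u]$ is invariant under $A_r$ if $ru\ne w_I$.
The space of the one remaining cell of type $\{r\}$ is the orthogonal complement of these, so it is
invariant too.
We therefore have a graded module.

By~\eqref{eq:two}, $[A_rH_u]$ is freely generated by the $B$--module $H_u$.
With Lemma~\ref{lem:tri}(i), this gives the condition of Definition~\ref{def:Fock} for the cells of
type $\{r\}$, and it shows that $K(u)=0$ for $u\ne e,w_I$.
Finally, $L^2(A_I)$ is freely generated by $H_e=L^2(B)$.
This gives $K(w_I)=0$, and then the condition for the cell $W_I$.
\end{proof}

\begin{example}\label{ex:M2}
Let $z$ be a unitary that generates a tracial algebra $Z$, and let $g=\diag(1,z)\in M_2(Z)$.
Let $A_s=M_2(\Cpx)$ and $A_t=gM_2(\Cpx)g^*$, and let $B$ be their common diagonal subalgebra.
Alternating products of odd length are off--diagonal, and those of length $2k$ are diagonal
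with entries that are multiples of $z^{\pm k}$.
So the pair is free to order $2m-1$ if
\[
\tau(z)=\tau(z^2)=\cdots=\tau(z^{m-1})=0.
\]
The copies $v_s=e_{12}$ and $v_t=ge_{12}g^*$ of the matrix unit $e_{12}$ satisfy $v_sv_t^*=ze_{11}$.
\end{example}

\begin{thm}\label{thm:marginal}
Let $S$ be a set, and let $m_{st}=m_{ts}\in\{2,3,\ldots,\infty\}$ for distinct $s,t\in S$.
The following are equivalent.
\begin{itemize}
\item[(i)] Condition~\eqref{eq:curv} holds.
\item[(ii)] Let $B\subseteq A_s\subseteq A_{st}$ be any tracial algebras such that each
$A_{st}=A_{ts}$ is generated by $A_s$ and $A_t$, which are free over $B$ to order $2m_{st}-1$.
Then there are embeddings of all the $A_{st}$ into one tracial algebra $M$ that agree on every $A_s$.
\end{itemize}
When these hold, $M$ can be chosen to be $W$--free for the Coxeter system with matrix $(m_{st})$.
\end{thm}
\begin{proof}
A set of three generators is spherical exactly when it violates~\eqref{eq:curv}.
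So if~(i) holds, then every spherical set has at most two elements.
The algebras $B$, $A_s$ and those $A_{st}$ with $m_{st}<\infty$ form a system, which is locally free by
Proposition~\ref{prop:ranktwo}.
Let $M$ be its reduced Coxeter product.
If $m_{st}=\infty$, then all alternating words in $s$ and $t$ are reduced.
By Proposition~\ref{prop:props}(i), $A_s$ and $A_t$ are then free over $B$ in $M$, so they generate a
copy of $A_{st}$.
This proves~(ii).

For the converse we use a determinant argument of the kind found in~\cite{ER}.
Suppose the indices $1,2,3$ violate~\eqref{eq:curv}, and read them modulo $3$.
Let $\lambda_1$ be a complex number of modulus one that is not a root of unity, and let
$\lambda_2=\lambda_3=1$.
Let $z_i$ be a unitary distributed uniformly on the $m_{i,i+1}$th roots of $\lambda_i$, and form
$A_{i,i+1}$ from $z_i$ as in Example~\ref{ex:M2}.
For any other index $s$, let $A_s=B$ and $A_{st}=A_t$.
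The hypothesis of~(ii) is satisfied.

If $M$ existed, then in the corner $e_{11}Me_{11}$ we would have
\[
z_1z_2z_3=v_1v_2^*\,v_2v_3^*\,v_3v_1^*=1,\qquad z_i^{m_{i,i+1}}=\lambda_i.
\]
Modulo scalars, the $z_i$ would generate a quotient of a spherical triangle group, which is finite.
So they would generate a nonzero finite dimensional algebra.
In a representation of it of dimension $d\ge1$, both $\det z_2$ and $\det z_3$ are roots of unity,
and hence so is $\det z_1$.
But $(\det z_1)^{m_{12}}=\lambda_1^d$, a contradiction.
\end{proof}

\begin{cor}
Let $y_1$ and $y_2$ lie in a tracial algebra containing $B$.
Suppose $(y_1,y_2)$ and $(y_2,y_1)$ have the same $B$--valued $*$--distribution, and suppose
$W^*(B,y_1)$ and $W^*(B,y_2)$ are free over $B$ to order four.
Then there is a sequence $x_1,x_2,\ldots$ in a tracial algebra containing $B$ whose $B$--valued
$*$--distribution is invariant under all permutations, and such that $(x_s,x_t)$ is distributed as
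$(y_1,y_2)$ whenever $s\ne t$.
\end{cor}
\begin{proof}
Take $S=\Nats$ and all $m_{st}=3$.
Apply Remark~\ref{rem:even}, Theorem~\ref{thm:marginal} and Corollary~\ref{cor:canon}(i).
\end{proof}

The next application involves spherical sets of arbitrary size.
It shows that the free pairs in a graph product can be replaced by any pairs that are free to order six.

\begin{cor}
Let $B=\Cpx$, and let $\Gamma$ be any simple graph with vertex set $S$.
Suppose $A_{st}=A_s\overline\otimes A_t$ when $s$ and $t$ are adjacent, and suppose that otherwise
$A_s$ and $A_t$ are free to order six in $A_{st}$.
Then the $A_{st}$ embed compatibly into one tracial algebra.
\end{cor}
\begin{proof}
Let $m_{st}=2$ for adjacent vertices and $m_{st}=4$ for all other pairs.
A triple in which two of the labels are $4$ is not spherical.
So every spherical set $I$ splits into singletons and pairs with label $4$, with label $2$ between
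different blocks.
Let $A_I$ be the tensor product of the algebras of these blocks.
This defines a system, which is free at each block by Remark~\ref{rem:even} and
Proposition~\ref{prop:ranktwo}.

Grade $L^2(A_I)$ by the tensor product of the gradings of the blocks.
Every cell of $W_I$ is a product of cells of the blocks.
By Lemma~\ref{lem:tri}(i), each space $K_J(w)$ is the tensor product of the corresponding spaces for
the blocks.
Since induction commutes with tensor products, we obtain a vacuum module.
So the system is locally free, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{An application to products of unitaries}
\label{sec:unitaries}

Fix tracial algebras $N\subseteq B$.
The case described in the introduction is $N=\Cpx$.

\begin{defi}
Let $u$ be a unitary that commutes with $N$, in a tracial algebra containing $B$.
A word
\begin{equation}\label{eq:word}
b_0u^{\epsilon_1}b_1\cdots u^{\epsilon_k}b_k\qquad(b_j\in B,\ \epsilon_j=\pm1)
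\end{equation}
is {\em reduced} if $E_N(b_j)=0$ whenever $0<j<k$ and $\epsilon_j\ne\epsilon_{j+1}$.
We say $u$ is {\em Haar to order $n$} if $\tau$ vanishes on all reduced words with $1\le k\le n$.
\end{defi}

For $N=\Cpx$, this means that the $B$--valued $*$--moments of $u$ of order at most $n$ are those of
a Haar unitary that is free from $B$.
If $u$ is Haar to order $n$, then so is $u^*$.

\begin{thm}\label{thm:product}
Let $m_1,m_2,m_3\ge2$ be integers with $\frac1{m_1}+\frac1{m_2}+\frac1{m_3}\le1$.
For $i=1,2,3$, let $u_i$ be a unitary in a tracial algebra $Q_i\supseteq B$ that commutes with $N$ and is
Haar to order $2m_i-2$.
Then the $Q_i$ embed into one tracial algebra, by embeddings that agree on $B$, in such a way that
\[
u_1u_2u_3=1.
\]
In particular, if three unitaries are Haar to order four, then their $B$--valued $*$--distributions
are those of $x$, $y$ and $xy$ for some unitaries $x$ and $y$ in a tracial algebra containing $B$.
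\end{thm}
\begin{proof}
Read indices modulo $3$.
Let $A_1$, $A_2$ and $A_3$ be copies of $M_2(B)$, with common subalgebra $C=\diag(B,N)$.
Let $g_i=\diag(1,u_i)$.
Embed $A_i$ into $M_2(Q_i)$ by inclusion, and embed $A_{i+1}$ by $a\mapsto g_iag_i^*$.
These embeddings agree on $C$, because $u_i$ commutes with $N$.

We claim that the two copies are free over $C$ to order $2m_i-1$.
Write $u=u_i$ and $g=g_i$.
A matrix $a\in M_2(B)$ satisfies $E_C(a)=0$ if and only if
\begin{equation}\label{eq:centered}
a(1,1)=0\qquad\text{and}\qquad E_N(a(2,2))=0.
\end{equation}
By Remark~\ref{rem:even}, it suffices to show that
\[
\tau(a_1\,ga_2g^*\,a_3\cdots ga_{2k}g^*)=0
\]
when $1\le k\le m_i-1$ and all $a_j$ satisfy~\eqref{eq:centered}.
A diagonal entry of this product is a sum of terms
\begin{equation}\label{eq:path}
a_1(n_0,n_1)\,\gamma_1\,a_2(n_1,n_2)\,\gamma_2\cdots a_{2k}(n_{2k-1},n_{2k})\,\gamma_{2k},
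\end{equation}
where $n_j\in\{1,2\}$ and $n_{2k}=n_0$.
Here $\gamma_j=1$ if $n_j=1$, while if $n_j=2$, then $\gamma_j$ is $u$ for odd $j$ and $u^*$ for even $j$.
In a nonzero term, no two consecutive indices $n_j$ equal $1$.
So there are at least one and at most $2k$ letters $u^{\pm1}$, and successive letters occur at distance
one or two.
At distance two they have the same exponent.
At distance one they are separated by an entry $a_j(2,2)$, which lies in $\ker E_N$.
Hence~\eqref{eq:path} is a reduced word with at most $2m_i-2$ letters, and its trace is zero.
This proves the claim.

Take $m_{i,i+1}=m_i$.
The algebras $C$, $A_i$ and $M_2(Q_i)$ form a system, since $\{1,2,3\}$ is not spherical.
By Proposition~\ref{prop:ranktwo} and Theorem~\ref{thm:main}, it has a realization $M$.
The corner $e_{11}Me_{11}$, with its normalized trace, contains the algebras
$Q_i=e_{11}M_2(Q_i)e_{11}$, and these embeddings agree on $B=e_{11}Ce_{11}$.
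Let $v_i$ be the matrix unit $e_{12}$ of $A_i$.
Then $v_iv_i^*=e_{11}$, $v_i^*v_i=e_{22}$ and $v_iv_{i+1}^*=u_ie_{11}$.
Therefore, in the corner,
\[
u_1u_2u_3=v_1v_2^*\,v_2v_3^*\,v_3v_1^*=e_{11}.
\]
For the last assertion, take all $m_i=3$ and let $u_3$ be the adjoint of the third given unitary.
\end{proof}

\begin{example}
Let $B=M_d(\Cpx)$ and let $N$ be its diagonal subalgebra.
The unitaries commuting with $N$ are the matrices $\diag(x_1,\ldots,x_d)$, where the $x_j$ are
unitaries in a tracial algebra.
Such a matrix is Haar to order $n$ exactly when $\tau$ vanishes on all nonempty freely reduced words
of length at most $n$ in the $x_j^{\pm1}$.
Hence any three traces of the free group on $d$ generators that vanish on the nontrivial elements of
length at most four are the joint distributions of
\[
(x_1,\ldots,x_d),\qquad(y_1,\ldots,y_d),\qquad(x_1y_1,\ldots,x_dy_d)
\]
for suitable unitaries in one tracial algebra.
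\end{example}

\begin{prop}
The last assertion of Theorem~\ref{thm:product} fails if order four is replaced by order three,
even when $N=\Cpx$ and $B$ is abelian.
\end{prop}
\begin{proof}
In the group $\langle a,b\mid bab^{-1}=a^2\rangle$, the subgroups $\langle a\rangle$ and
$\langle b\rangle$ are infinite and intersect trivially.
Let $G$ be the HNN extension of this group with stable letter $u$ satisfying $uau^{-1}=b$.
In the von Neumann algebra of $G$, let $B$ be the subalgebra generated by $a$.

To see that $u$ is Haar to order three, it is enough, by linearity and normality, to consider reduced
words~\eqref{eq:word} whose coefficients are powers of $a$.
If such a word is trivial in $G$ and $1\le k\le3$, then its exponent sum in $u$ is zero, so $k=2$ and
$\epsilon_1=-\epsilon_2$.
The middle coefficient is then $a^j$ with $j\ne0$, and we get $b^j\in\langle a\rangle$ or
$a^j\in\langle b\rangle$.
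Both are impossible.

Suppose $u_1u_2u_3=1$, where each $u_i$ has the same $B$--valued $*$--distribution as $u$.
Let
\[
a_1=a,\qquad a_2=u_1au_1^*,\qquad a_3=(u_1u_2)a(u_1u_2)^*.
\]
The relations $(u_iau_i^*)a(u_iau_i^*)^{-1}=a^2$ give
\[
a_2a_1a_2^{-1}=a_1^2,\qquad a_3a_2a_3^{-1}=a_2^2,\qquad a_1a_3a_1^{-1}=a_3^2.
\]
These three relations define the trivial group (see~\cite{H} or~\cite[I.1.4]{Se}).
Thus $a=1$, contradicting $\tau(a)=0$.
\end{proof}

\end{document}
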